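\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Soliton resolution for the Zakharov system]
{Approximate soliton resolution for small solutions of the 1D Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider any solution of the one-dimensional Zakharov system with mass $O(\varepsilon)$ and with energy $O(\varepsilon^3)$ in some subsonic frame. We prove that on every sufficiently long time interval, outside a small proportion of the times, the Langmuir field is a sum of widely separated solitary waves, up to an error $o(\varepsilon)$ in $L^\infty$. No symmetry, decay or closeness to a solitary wave is assumed. The statement is false for the limiting cubic Schrödinger equation, because of its breathers. The main step is an analogue of Saari's conjecture: a recurrent solution of the cubic equation with constant $L^4$ norm is a soliton.
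\end{abstract}

\maketitle

\section{Introduction and main result}

We study the long time behaviour of the solutions of the Zakharov system
\begin{equation}\label{Z}
\left\{\begin{aligned}
i\partial_t u&=-\partial_x^2u-nu\\
\partial_t n&=-\partial_x v\\
\partial_t v&=-\partial_x n+\partial_x(|u|^2)
\end{aligned}\right.
\end{equation}
on $\R\times\R$. It couples a complex Langmuir field $u$ to a real ion sound wave $(n,v)$; see \cite{Za}. The flow is globally defined on the energy space $H^1\times L^2\times L^2$ (see \cite{BoCo,GTV}), and it preserves
\begin{gather*}
\mathcal M=\int|u|^2,\qquad
\mathcal P=\Im\int\bar u\,\partial_xu+\int nv,\\
\mathcal E=\int\Big(|\partial_xu|^2-n|u|^2+\frac{n^2+v^2}2\Big).
\end{gather*}
Set $\phi_\omega(x)=\sqrt{2\omega}\sech(\sqrt\omega x)$. For $\omega>0$, $\beta\in(-1,1)$ and $\sigma,\gamma\in\R$, the triple
\begin{equation}\label{sw}
\Big(\sqrt{1-\beta^2}\,\phi_\omega(x-\sigma)e^{i(\beta x/2+\gamma)},\ \phi_\omega^2(x-\sigma),\ \beta\phi_\omega^2(x-\sigma)\Big)
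\end{equation}
is the profile of a solitary wave of speed $\beta$. These waves are orbitally stable \cite{Oh,Wu}, and solutions behaving like sums of them are constructed in \cite{Ri}.

A Langmuir field of amplitude $\varepsilon$ and width $\varepsilon^{-1}$ is governed, for times of order $\varepsilon^{-2}$, by the cubic Schrödinger equation (see \cite{SW,MN}). We normalise it as
\begin{equation}\label{nls}
i\partial_tw+\partial_x^2w+2|w|^2w=0.
\end{equation}
Its solitons are the solutions with profile
\begin{equation}\label{sol}
\eta\sech(\eta(x-\sigma))e^{i(\xi x+\gamma)},\qquad\eta>0,\quad\xi,\sigma,\gamma\in\R.
\end{equation}
Equation \eqref{nls} is integrable \cite{ZS}. It also has many breathers, that is, bound states of solitons travelling together, such as the solution with data $2\sech x$ \cite{SY}.

Now, we ask which of these structures survive in \eqref{Z} for longer times. First, consider the vicinity of one solitary wave. There, perturbing \eqref{nls} may restore asymptotic stability in the energy space, as shown in \cite{Ma1,GR1} for semilinear perturbations. With this question in mind, Martel and Rialland \cite{MR} proved that small solitary waves of \eqref{Z} have neither an internal mode nor a resonance. Decay results for \eqref{Z} in certain regions of space-time are given in \cite{Mar}.

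Second, for general data, the soliton resolution conjecture predicts a decomposition into decoupled solitary waves and a dispersive part. For \eqref{nls}, such a description is proved in \cite{BJM} for generic localised data, and breathers have to be included in it. For non-integrable wave equations we refer to \cite{DJKM}. For non-integrable Schrödinger equations, the known results construct an attractor without identifying its elements \cite{Tao}, or are of a statistical nature \cite{Ch}; see \cite{HJW} for a recent account. In the case of \eqref{Z}, the physics literature indicates that oscillating structures lose energy by emitting sound \cite{Gib,Kiv,OR}.

We prove that this mechanism leaves only the solitary waves, for all solutions in the Schrödinger regime.

\begin{theorem}\label{thm1}
Let $\beta\in(-1,1)$, $R\geqslant1$ and $\delta\in(0,1)$. There exist $\varepsilon_0>0$ and $C>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$. Let $(u,n,v)$ be a solution of \eqref{Z} in the energy space such that
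\begin{equation}\label{hyp}
\mathcal M\leqslant R\varepsilon,\qquad\mathcal E-\beta\mathcal P+\frac{\beta^2}4\mathcal M\leqslant R\varepsilon^3,
\end{equation}
and let $I$ be any bounded interval of length $|I|\geqslant\varepsilon^{-10}$.

Then, for all $t\in I$ outside a set of measure at most $\delta|I|$, there exist an integer $0\leqslant N\leqslant C$ and profiles $(u_k,n_k,v_k)_{1\leqslant k\leqslant N}$ of the form \eqref{sw}, with parameters
\[
\frac\varepsilon C\leqslant\sqrt{\omega_k}\leqslant C\varepsilon,\qquad|\beta_k-\beta|\leqslant C\varepsilon,\qquad|\sigma_k-\sigma_l|\geqslant\frac1{\delta\varepsilon}\quad(k\neq l),
\]
such that
\[
\Big\|u(t)-\sum_{k=1}^Nu_k\Big\|_{L^\infty(\R)}\leqslant\delta\varepsilon
\]
and, for each $k$,
\[
\|(n,v)(t)-(n_k,v_k)\|_{L^2(|x-\sigma_k|\leqslant1/(\delta\varepsilon))}\leqslant\delta\varepsilon^{3/2}.
\]
\end{theorem}

Assumption \eqref{hyp} holds, for some $R$, for the data
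\[
\big(\varepsilon e^{i\beta x/2}u_0(\varepsilon x),\ \varepsilon^2n_0(\varepsilon x),\ \varepsilon^2v_0(\varepsilon x)\big),
\]
where $(u_0,n_0,v_0)$ is an \emph{arbitrary} element of the energy space. If moreover the second quantity in \eqref{hyp} is at most $-\varepsilon^3/R$, then $\|u(t)\|_{L^\infty}\gtrsim\varepsilon$ for all $t$, and so $N\geqslant1$ for $\delta$ small.

Theorem \ref{thm1} rests on a rigidity property of \eqref{nls}. We call a non-zero $H^1$ solution $w$ of \eqref{nls} \emph{recurrent} if, for every $\delta>0$, the set of $t\geqslant0$ such that
\[
\inf_{y,\theta\in\R}\|e^{i\theta}w(t,\cdot+y)-w(0)\|_{L^2}<\delta
\]
has positive lower density. Periodic and quasi-periodic breathers are examples.

\begin{theorem}\label{thm2}
Let $(w_k)$ be a finite or countable family of recurrent solutions of \eqref{nls} with $\sum_k\|w_k\|_{L^2}^2<\infty$, and let $p_k\in(0,1]$. If
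\[
\sum_kp_k\int_\R|w_k(t,x)|^4\dd x
\]
is finite and independent of $t$, then every $w_k$ is a soliton.
\end{theorem}

\begin{remark}
The conclusion of Theorem \ref{thm1} is false for \eqref{nls}, since the orbit of a breather stays away from all sums of widely separated solitons. For the same reason, it is false for \eqref{Z} on intervals of length $O(\varepsilon^{-2})$. Theorem \ref{thm1} shows that no solution satisfying \eqref{hyp} can follow a given breather of \eqref{nls} during a time $\varepsilon^{-10}$. The exponent $10$ is not meant to be optimal.
\end{remark}

\begin{remark}
Theorem \ref{thm1} is not the full soliton resolution conjecture. The relative error and the proportion of exceptional times tend to $0$ with $\varepsilon$, uniformly over all solutions and all long intervals. We do not prove that they tend to $0$ as $t\to\infty$ for fixed $\varepsilon$. The constant $\varepsilon_0$ is obtained by compactness.
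\end{remark}

\begin{remark}
By the virial identity, a localised solution of \eqref{nls} with constant variance has constant $L^4$ norm. Theorem \ref{thm2} is thus the analogue, for bound states of \eqref{nls}, of the conjecture of Saari \cite{Sa} that a motion of $N$ bodies with constant moment of inertia is a relative equilibrium. The linearisation of this constraint at a soliton is the orthogonality to $Q+2yQ'$ (with $Q=\phi_1$) which plays the key role in \cite{MR}. Families are needed because distant structures could cancel each other's sound.
\end{remark}

Let us explain formally how Theorem \ref{thm2} leads to Theorem \ref{thm1}; the proof is in Section \ref{S4}. The sound emitted along a characteristic of the wave equation is the derivative of the integral of $|u|^2$ along this line. The energy being finite, this integral is almost the same on neighbouring lines, most of the time. By the conservation laws, so is the integral of $|u|^4$. This is the assumption of Theorem \ref{thm2} for the family of bound states met by the line.

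Several tools come from earlier work. The reduction to a rigidity property of limiting objects follows the strategy of \cite{MM}. The use of measures on profiles modulo translations is in the spirit of \cite{MV}, and the interaction virial identities are those of \cite{PV,DM}. Limits of multi-solitons and their entire tau functions are classical objects \cite{Mc,SeWi}, and we use a matrix formula of the type given in \cite{ADM}.

\subsection*{Notation}
We write $f\lesssim g$ when $f\leqslant Cg$ for a constant $C$ which may depend on the fixed parameters. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. We set $y_\pm=\max(\pm y,0)$. We fix a smooth even function $\zeta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Sequences are indexed by $m$, and subsequences are not relabelled.

\section{Basic properties of the cubic equation}\label{S2}

For $w\in H^1$, set
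\[
\rho=|w|^2,\qquad j=2\Im(\bar ww_x),\qquad T=4|w_x|^2-\rho_{xx}-2\rho^2.
\]
Let $M$, $J$, $K$, $P$ be the integrals of $\rho$, $j$, $|w_x|^2$, $\rho^2$. Set $E=K-P$ and
\[
K_\xi=\|w_x-i\xi w\|_{L^2}^2=K-\xi J+\xi^2M,\qquad\text{so that}\quad\min_\xi4K_\xi=4K-\frac{J^2}M.
\]
The flow $\Phi_t$ of \eqref{nls} on $H^1$ is continuous for the $L^2$ and $H^1$ norms and preserves $M$, $J$, $E$. We have
\begin{equation}\label{laws}
\rho_t+j_x=0,\qquad j_t+T_x=0.
\end{equation}
For smooth solutions, the local conservation of energy gives
\begin{equation}\label{Tt}
T_t=2(\rho^2)_t+\partial_x\big(8\Re(\bar w_xw_t)-\rho_{tx}\big).
\end{equation}

For $R\geqslant1$, let $\B=\{w\in H^1:M\leqslant R,\ E+R^2M\leqslant2R^3\}$. Since $P\leqslant(K+M^3)/2$, we have $E+R^2M\geqslant K/2$ when $M\leqslant R$. By the Brezis--Lieb lemma, $E+R^2M$ is then weakly lower semicontinuous on $\{M\leqslant R\}$. Hence $\B$ is compact for the weak topology, which on $\B$ is that of locally uniform convergence. We always use this topology on $\B$. The map $(t,w)\mapsto\Phi_tw$ is continuous from $\R\times\B$ to $\B$, because limits of solutions are solutions, and solutions in $L^\infty_tH^1$ are unique.

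\subsection{The spectral problem}
We recall classical facts on the system
\begin{equation}\label{zs}
\psi'=\begin{pmatrix}-iz&w\\-\bar w&iz\end{pmatrix}\psi,\qquad\Im z>0.
\end{equation}
We refer to \cite{ZS,FT}, to \cite{BC} for genericity, and to \cite{DP,KT} for Darboux transforms.

\smallskip\noindent(a) There are solutions $\psi_-\sim e^{-izx}(1,0)$ at $-\infty$ and $\psi_+\sim e^{izx}(0,1)$ at $+\infty$. They are holomorphic in $z$, depend continuously on $w\in L^2$, and satisfy $|\psi_\pm|\leqslant e^{\mp x\Im z}$. The function $a=\det(\psi_-,\psi_+)$ satisfies $|a|\leqslant1$ and $|a-1|\leqslant e^{M/(2\Im z)}-1$. Its zeros $\lambda_l=\xi_l+i\kappa_l$, counted with multiplicity, are the \emph{eigenvalues} of $w$. At an eigenvalue, $\psi_-=b\psi_+$ with $b\neq0$. Multiplying $w$ by $e^{i\xi x}$ shifts the eigenvalues by $-\xi/2$.

\smallskip\noindent(b) A Schwartz function $w$ is \emph{generic} if $a$ has finitely many zeros in $\{\Im z\geqslant0\}$, all simple and non-real. Generic functions are dense in $H^1$, and satisfy
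\begin{equation}\label{trace}
\begin{aligned}
M&=4\sum_l\kappa_l+\frac1\pi\int_\R\log|a|^{-2},\\
E&=\sum_l\Big(16\kappa_l\xi_l^2-\frac{16}3\kappa_l^3\Big)+\frac4\pi\int_\R\xi^2\log|a(\xi)|^{-2}\dd\xi.
\end{aligned}
\end{equation}

\smallskip\noindent(c) The function $a$ is invariant under the flow, translations and changes of phase. For the eigenvalue $\lambda_l$,
\begin{equation}\label{b}
\big|b\big(e^{i\theta}w(t,\cdot+y)\big)\big|=|b(w(0))|\,e^{-2\kappa_l(y+4\xi_lt)}.
\end{equation}
These facts pass from generic solutions to $H^1$ solutions by (a) and (b).

\smallskip\noindent(d) If $\psi\neq0$ solves \eqref{zs} at $z=\lambda$, the function $w+4(\Im\lambda)\psi_1\bar\psi_2/|\psi|^2$ is a \emph{Darboux transform} of $w$ at $\lambda$. It differs from $w$ by at most $2\Im\lambda$. For locally uniform convergence, it depends continuously on $w$, $\lambda$ and the direction of $\psi(0)$.

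Let $w$ be a generic solution and $\lambda$ an eigenvalue. The transform built at each time from the eigenfunction is a generic solution $w'$, for which $a$ is replaced by $a(z)(z-\bar\lambda)/(z-\lambda)$. We say that $\lambda$ has been \emph{removed}. Conversely, $w(t)$ is a Darboux transform of $w'(t)$ at $\lambda$.

\smallskip\noindent(e) Successive Darboux transforms of $0$ at distinct points $i\kappa_1,\dots,i\kappa_N$ give, for a dense set of directions, the initial value of a \emph{multi-soliton}
\begin{equation}\label{multi}
w=2\,\mathbf 1^TD(G+D^*GD)^{-1}\mathbf 1.
\end{equation}
Here $\mathbf 1=(1,\dots,1)^T$, $G_{kl}=(\kappa_k+\kappa_l)^{-1}$, and $D=\diag(d_le^{-2\kappa_lx+4i\kappa_l^2t})$ with $d_l\neq0$. This solution has mass $4\sum\kappa_l$ and negative energy.

\smallskip
Let generic functions converge to $w$ in $H^1$. By \eqref{trace}, their eigenvalues with imaginary part larger than $\eta>0$ stay in a compact set. By the Hurwitz theorem, these eigenvalues converge to those of $w$, provided $\eta$ is not one of the $\kappa_l$. In particular $4\sum\kappa_l\leqslant M(w)$. Applying \eqref{trace} to approximations of $e^{-i\xi x}w$, we also see that
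\begin{equation}\label{coer}
K_\xi(w)\geqslant P(w)\quad\text{for all $\xi$, if $w$ has no eigenvalue.}
\end{equation}

\begin{lemma}\label{Leig}
If $w_m\to w$ in $\B$ and $\lambda$ is an eigenvalue of $w$, then along a subsequence $w_m$ has an eigenvalue $\lambda_m\to\lambda$.
\end{lemma}

\begin{proof}
By the bounds in (a), the solutions $\psi_\pm$ of $w_m$ at $z=\lambda$ converge, along a subsequence, to solutions for $w$ which decay at $\pm\infty$. Both limits are multiples of the eigenfunction, so $a_m(\lambda)\to0$. The $a_m$ form a normal family and are close to $1$ for large $\Im z$. The Hurwitz theorem concludes the proof.
\end{proof}

\subsection{Stationary measures}
The space $\B^*=\B\setminus\{0\}$ is locally compact. If $\mathcal K\subset\B^*$ is compact, there is $A$ such that $\int_{-A}^A|w|^2\geqslant1/A$ on $\mathcal K$. Therefore
\begin{equation}\label{count}
|\{x:w(\cdot+x)\in\mathcal K\}|\leqslant2A^2R\qquad\text{for all }w\in\B.
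\end{equation}

Let $Y$ be the quotient of $\B^*$ by translations, with the distance induced by $L^2$. Each class has a unique representative with $\int|w|^2\tanh x=0$. Thus a translation invariant Radon measure $\mu$ on $\B^*$ can be written
\[
\int F\dd\mu=\int_Y\int_\R F(w(\cdot+x))\dd x\dd\pi(w)
\]
for a unique Borel measure $\pi$ on $Y$. We call $\mu$ \emph{stationary} if it is also invariant under $\Phi_t$ and $\int M\dd\pi<\infty$.

A sequence $U_m\in C(\R;\B)$ is an \emph{approximate solution} if the following holds: whenever $U_m(t_m,\cdot+x_m)\to w$ along a subsequence, $U_m(t_m+t,\cdot+x_m)\to\Phi_tw$ locally uniformly in $t$. By compactness, the distance in $\B$ between $U_m(s+t,\cdot+x)$ and $\Phi_tU_m(s,\cdot+x)$ then tends to $0$, uniformly in $s$, $x$ and bounded $t$.

\begin{lemma}\label{Lstat}
Let $U_m$ be an approximate solution, let $D_m\to\infty$ and let $L_m\to\infty$, the value $L_m=\infty$ being allowed. Along a subsequence, the measures
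\[
\mu_m(F)=\frac1{D_m}\int_0^{D_m}\int_\R F(U_m(t,\cdot+x))\,\zeta(x/L_m)\dd x\dd t,\qquad F\in C_c(\B^*),
\]
converge vaguely to a stationary measure $\mu$. For any stationary measure, $\pi$-almost every $w$ generates a recurrent solution, and
\begin{equation}\label{vir}
\int\Big(4K-\frac{J^2}M\Big)\dd\pi=2\int P\dd\pi<\infty.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{count}, the $\mu_m$ are bounded on compact sets. Translating $F$ changes $\mu_m(F)$ by $O(1/L_m)$, and replacing $F$ by $F\circ\Phi_t$ changes it by $o(1)$. Moreover $\int M\dd\pi=\int|w(0)|^2\dd\mu\leqslant R$. Thus $\mu$ is stationary.

For $M_0>0$, the restriction of $\pi$ to $\{M\geqslant M_0\}$ is a finite invariant measure. Recurrence follows from Birkhoff's theorem, applied to a countable basis of $Y$.

Let $h(x)=A\tanh(x/A)$. By \eqref{laws},
\[
\frac{\mathrm d}{\mathrm dt}\iint h(x-x')j(x)\rho(x')=\iint h'(x-x')\big(T(x)\rho(x')-j(x)j(x')\big).
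\]
Both double integrals are bounded functions on $Y$. Hence the right-hand side, divided by $M$, has zero integral on $\{M\geqslant M_0\}$. As $A\to\infty$, it converges boundedly to $M(4K-2P)-J^2$. Letting $M_0\to0$ and using $P\lesssim M$, we get \eqref{vir}.
\end{proof}

\begin{lemma}\label{Ldisp}
For any $R$ and $\delta>0$, there exist $\eta>0$ and $D_0$ with the following property. If $w$ is a solution of \eqref{nls} in $\B$ whose eigenvalues all satisfy $\kappa_l\leqslant\eta$, then
\[
\frac1D\int_0^D\|w(t)\|_{L^\infty}\dd t\leqslant\delta\qquad\text{for all }D\geqslant D_0.
\]
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\eta_m\to0$ and $D_m\to\infty$, and apply Lemma \ref{Lstat} with $L_m=\infty$. The functions of $\B$ are equicontinuous, so $\mu\neq0$. By Lemma \ref{Leig}, no element of the support of $\mu$ has an eigenvalue. Then \eqref{coer} gives $4K-J^2/M\geqslant4P>0$ almost everywhere, which contradicts \eqref{vir}.
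\end{proof}

\subsection{Recurrent solutions}

\begin{lemma}\label{Lrec}
Let $w$ be recurrent. After a Galilean transformation, its eigenvalues form a non-empty, finite or infinite sequence $i\kappa_l$ with $\kappa_1\geqslant\kappa_2\geqslant\cdots$, and the following holds.
\begin{itemize}
\item[(i)] For every $\delta>0$, the set of $t\geqslant0$ such that $\inf_\theta\|e^{i\theta}w(t)-w(0)\|_{L^2}<\delta$ has positive lower density.
\item[(ii)] There are multi-solitons \eqref{multi} which converge to $w$ in $L^2$ at each time, and whose parameters converge to $(\kappa_l)$ in $\ell^1$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{Ldisp}, $w$ has an eigenvalue. If $e^{i\theta_m}w(t_m,\cdot+y_m)\to w(0)$ in $L^2$, then \eqref{b} and the continuity of $b$ give $y_m+4\xi_lt_m\to0$ for every $l$. Taking $t_m\to\infty$, we see that all the $\xi_l$ are equal. A Galilean transformation preserves recurrence and makes them zero. Then $y_m\to0$ for any such sequence, which proves (i).

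Fix $N$, at most equal to the number of eigenvalues, and let $\delta\in(0,1)$. By (i), the set $\mathcal T$ of $t\geqslant0$ such that $\inf_\theta\|e^{i\theta}w(t)-w(0)\|_{L^\infty}\leqslant\delta$ has lower density $d>0$. By \eqref{trace}, removing eigenvalues from a generic solution decreases the mass and increases the energy by at most $M^3/12$. So all the solutions below lie in a set $\B$ independent of $\delta$. Apply Lemma \ref{Ldisp} with $\delta d/4$ in place of $\delta$. We may assume that $\eta<\kappa_N$ and that $\eta$ is not one of the $\kappa_l$. Take $D\geqslant D_0$ such that $|\mathcal T\cap[0,D]|\geqslant dD/2$.

Choose a generic solution $w^\sharp$ close to $w$, so that $\|w^\sharp-w\|_{L^\infty}\leqslant\delta$ on $[0,D]$, and so that its eigenvalues $\lambda_l^\sharp$ with imaginary part larger than $\eta$ satisfy $\sum|\lambda_l^\sharp-i\kappa_l|\leqslant\delta$. Removing those with $l>N$, we get a solution $w'$ such that
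\[
\|w'-w^\sharp\|_{L^\infty}\leqslant2\sum_{l>N}\kappa_l+2\delta.
\]
Removing next $\lambda_1^\sharp,\dots,\lambda_N^\sharp$, we get a solution $w''$ to which Lemma \ref{Ldisp} applies. Hence $\|w''(t)\|_{L^\infty}\leqslant\delta$ for some $t\in\mathcal T\cap[0,D]$. At this time, $w'(t)$ is obtained from $w''(t)$ by $N$ Darboux transforms.

Let $\delta\to0$ along a sequence for which the phases and the $N$ directions converge. We obtain a function $W_N$, deduced from $0$ by Darboux transforms at $i\kappa_1,\dots,i\kappa_N$, such that $\|W_N-w(0)\|_{L^\infty}\leqslant2\sum_{l>N}\kappa_l$. By (d) and (e), $W_N$ is a locally uniform limit of multi-solitons whose parameters tend to $\kappa_1,\dots,\kappa_N$.

A diagonal argument now gives multi-solitons converging locally uniformly to $w(0)$, with parameters converging in $\ell^1$. Their masses tend to $4\sum\kappa_l\leqslant M(w)$. So the convergence holds in $L^2$ at $t=0$, and then at every time.
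\end{proof}

\section{Proof of the rigidity property}\label{S3}

In this section we prove Theorem \ref{thm2}. Galilean transformations do not change its assumptions, so we normalise each $w_k$ as in Lemma \ref{Lrec}. We extend the solutions to complex $(t,x)$ and study their poles.

\subsection{The tau function}

\begin{lemma}\label{Ltau}
Let $w$ be as in Lemma \ref{Lrec}, with mass $M$. There exist entire functions $\tau$ and $g$ on $\C^2$, with $\tau(0,0)=1$, such that $\tau>0$ and $w=g/\tau$ on $\R^2$, and such that the following holds.
\begin{itemize}
\item[(i)] On $\R^2$, the function $\varphi=\log\tau$ satisfies
\[
\varphi_{xx}=\rho,\qquad\varphi_{tx}=-j,\qquad\varphi_{tt}=T,\qquad\varphi_x=-\int_x^\infty\rho.
\]
\item[(ii)] For $(t_0,x_0)\in\R^2$ and complex $t$, $x$ with $|t|,|x|\leqslant A$,
\[
\Big|\frac{\tau(t_0+t,x_0+x)}{\tau(t_0,x_0)}-1\Big|+\Big|\frac{g(t_0+t,x_0+x)}{\tau(t_0,x_0)}\Big|\leqslant CM,
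\]
where $C$ depends only on $A$ and on an upper bound for $M$.
\item[(iii)] For $x\in\R$ and $t\in\C$, $|\tau(t,x)|\leqslant\tau(0,x)e^{2M^2|t|}$.
\item[(iv)] For $x\geqslant0$ and $|\Im t|\leqslant x/(4\kappa_1)$, $\log|\tau(t,x)|\leqslant o(x+|t|)$ as $x+|t|\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Multi-solitons.} For \eqref{multi}, set
\[
B=G^{1/2}\diag(\kappa_l)G^{-1/2},\qquad\Gamma=G^{1/2}DG^{-1/2},\qquad q=G^{-1/2}\mathbf 1.
\]
Then $B+B^*=qq^*$, $|q|^2=M/2$, and
\[
w=2q^*\Gamma(I+\Gamma^*\Gamma)^{-1}q.
\]
Put $B$ in upper triangular form in an orthonormal basis, with decreasing diagonal. After adjusting phases, the relation $B+B^*=qq^*$ gives
\begin{equation}\label{tri}
B_{ll}=\kappa_l,\qquad B_{kl}=2\sqrt{\kappa_k\kappa_l}\quad(k<l),\qquad\text{so that}\quad\|B\|_2\leqslant2\sum\kappa_l=\frac M2.
\end{equation}

Define $\tau=\det(I+\Gamma^*\Gamma)$ and $g=w\tau$. We normalise them at the end of the proof. We have
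\[
(\Gamma^*\Gamma)_x=-2\Gamma^*qq^*\Gamma,\qquad(\Gamma\Gamma^*)_x=-2\Gamma qq^*\Gamma^*.
\]
Thus $\varphi_x=-2|q|^2+2q^*(I+\Gamma\Gamma^*)^{-1}q$ and $\varphi_{xx}=|w|^2$. Since $\varphi$ and its derivatives vanish as $x\to+\infty$, (i) follows from \eqref{laws}.

For complex $(t,x)$, we replace $\Gamma^*$ by $\Gamma(\bar t,\bar x)^*$. Let $\Gamma_0=\Gamma(t_0,x_0)$, and set
\begin{gather*}
V_1=(I+\Gamma_0^*\Gamma_0)^{-1/2},\qquad V_2=\Gamma_0V_1,\\
X(t,x)=-2xB+4itB^2,\qquad W=e^{X(\bar t,\bar x)^*}e^{X(t,x)}.
\end{gather*}
We have $V_1^*V_1+V_2^*V_2=I$. With $H=I+V_2^*(W-I)V_2$, we find at the point $(t_0+t,x_0+x)$
\[
\tau=\tau(t_0,x_0)\det H,\qquad w=2q^*e^XV_2H^{-1}V_1q.
\]
The derivative of $e^{-2xB^*}e^{-2xB}$ is $-2e^{-2xB^*}qq^*e^{-2xB}$, and $\|B^2\|_1\leqslant M^2/4$. Hence $\|H-I\|_1\leqslant\|W-I\|_1\leqslant CM$ for $|t|,|x|\leqslant A$. This gives (ii), because
\[
|\det H-1|\leqslant e^{\|H-I\|_1}-1,\qquad\|(\det H)H^{-1}\|\leqslant e^{\|H-I\|_1}.
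\]

For a matrix $Z$, let $\mathfrak s(Z)$ be the sum of the logarithms of its singular values larger than $1$. Then $e^{\mathfrak s(Z)}$ is the norm of $Z$ acting on the exterior algebra. So $\mathfrak s(ZZ')\leqslant\mathfrak s(Z)+\mathfrak s(Z')$ and $\mathfrak s(e^Z)\leqslant\|Z\|_1$. The matrix $H=V_1^*V_1+V_2^*WV_2$ is a compression of $I\oplus W$, and therefore
\begin{equation}\label{ext}
\log|\det H|\leqslant\mathfrak s(e^{X(t,x)})+\mathfrak s(e^{X(\bar t,\bar x)}).
\end{equation}
Taking $x=0$ in \eqref{ext}, we get (iii).

\emph{Passage to the limit.} Consider the multi-solitons of Lemma \ref{Lrec}, and divide their functions $\tau$ and $g$ by $\tau(0,0)$. By (ii), these functions form normal families. Also by (ii), $\tau$ is locally bounded below on $\R^2$. The limits along a subsequence satisfy (i), (ii) and (iii).

To prove (iv), fix $N$ such that $\kappa_N>\kappa_{N+1}$, or equal to the number of eigenvalues if it is finite. Split \eqref{tri} into a first diagonal block $B'$ of size $N$, a second diagonal block $B''$, and a corner. Along the sequence, the three blocks converge in norm, and the limits of $B'$ and $B''$ have disjoint spectra. Solving the Sylvester equation, we conjugate $B$ to $B'\oplus B''$ by a matrix $I+Z$, where $Z^2=0$ and $Z$ is uniformly bounded and of rank at most $N$. This changes $\mathfrak s(e^X)$ by at most a constant $C_N$.

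In the region of (iv), the eigenvalues of $-2xB'+4it(B')^2$ have non-positive real part. So the first block contributes at most $C_N\log(2+x+|t|)$ to $\mathfrak s(e^X)$. Since $e^{-2xB''}$ is a contraction for $x\geqslant0$, the second block contributes at most $4|t|\|B''\|_2^2$. By \eqref{ext}, we obtain in the limit
\[
\log|\tau(t,x)|\leqslant C_N\log(2+x+|t|)+32|t|\Big(\sum_{l>N}\kappa_l\Big)^2.
\]
The last sum can be made arbitrarily small, and (iv) follows.
\end{proof}

We shall use the following consequence of (i) and (ii). For real $(t_m,x_m)$, the functions $\tau(t_m+\cdot,x_m+\cdot)/\tau(t_m,x_m)$ converge along a subsequence to an entire function $\tau_*$, positive on $\R^2$. The corresponding translates of $w$ converge with all their derivatives on $\R^2$, and their limit determines the Hessian of $\log\tau_*$. Thus, for some affine function $\ell$,
\begin{equation}\label{lim}
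\begin{aligned}
\tau_*&=e^{\ell}&&\text{if the translates of $w$ tend to $0$,}\\
\tau_*&=e^{\ell}\tau&&\text{if they tend to $e^{i\theta}w$.}
\end{aligned}
\end{equation}

\subsection{Extension of the tails to complex times}
Let $\tau_k$ and $g_k$ be associated with $w_k$. Outside the zeros of $\tau_k$, the functions $w_k$, $\bar w_k$ and $\rho_k=w_k\bar w_k$ extend holomorphically from $\R^2$. For $\bar w_k$, the extension is $\overline{w_k(\bar t,\bar x)}$.

\begin{lemma}\label{Ltail}
Let $A>0$. For any sufficiently large finite set of indices $\mathcal I$, there exists $X>0$ with the following properties. Set $\Omega_k=\{x\in\R:|x|\geqslant X\}$ for $k\in\mathcal I$, and $\Omega_k=\R$ otherwise.
\begin{itemize}
\item[(i)] $\tau_k(t,x)\neq0$ if $|t|\leqslant A$ and $\operatorname{dist}(x,\Omega_k)\leqslant A$.
\item[(ii)] The function $\sum_kp_k\int_{\Omega_k}\rho_k(t,x)^2\dd x$ is holomorphic for $|t|<A/4$.
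\end{itemize}
\end{lemma}

\begin{proof}
We claim that $|\tau_k(t,x_0+x)|\geqslant c\,\tau_k(0,x_0)$ for $x_0\in\Omega_k$ and $|t|,|x|\leqslant A$, with $c>0$. For $k\notin\mathcal I$ this follows from Lemma \ref{Ltau} (ii), since $M(w_k)$ is small. For $k\in\mathcal I$ and $X$ large it follows from the first case of \eqref{lim}. This proves (i). It also shows that $|\rho_k(t,x)|\leqslant C_0$ for $|t|\leqslant A$ and $x\in\Omega_k$, uniformly in $k$.

Let $|t|<A/4$ be non-real, and consider the half-disc of radius $A$ containing $t$. Let $\omega_t$ be the restriction to the diameter of the harmonic measure at $t$. Its mass $\theta$ is at least $1/2$. By the subharmonicity of $\log|\rho_k(\cdot,x)/C_0|\leqslant0$ and Jensen's inequality,
\[
\Big|\frac{\rho_k(t,x)}{C_0}\Big|^2\leqslant\frac1\theta\int_{-A}^A\frac{\rho_k(t',x)}{C_0}\dd\omega_t(t').
\]
Hence $\int_{\Omega_k}|\rho_k(t,x)|^2\dd x\lesssim M(w_k)$, uniformly for $|t|<A/4$. These bounds are summable in $k$, and (ii) follows from Morera's theorem.
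\end{proof}

\subsection{Separation of the zeros}
For real $t$, the zeros of $\tau_k(t,\cdot)$ are non-real. We now use the assumption of Theorem \ref{thm2} to show that the upper ones cannot be joined to the lower ones through complex times.

\begin{lemma}\label{Lsep}
No irreducible component of the curve $\{\tau_k=0\}\subset\C^2$ contains both a point with $t\in\R$, $\Im x>0$ and a point with $t\in\R$, $\Im x<0$.
\end{lemma}

\begin{proof}
By Lemma \ref{Ltail} (i), no function $\tau_k(t,\cdot)$ vanishes identically. So there is a countable set $\mathcal D\subset\C$ such that, near each of its points with $t\notin\mathcal D$, each curve $\{\tau_k=0\}$ is a holomorphic graph $x=x(t)$ of constant multiplicity.

Suppose that a component of $\{\tau_{k_0}=0\}$ contains two points as in the statement. Moving them slightly, we may assume that their times are not in $\mathcal D$. The points of the component with $t\notin\mathcal D$ form a path-connected set. So the two points are joined by a path $(t(\sigma),x(\sigma))$, $\sigma\in[0,1]$, in the component, with $t(\sigma)\notin\mathcal D$. Choose $A$ such that $t(\sigma)$ stays in $\Delta=\{|t|<A/4\}$, and apply Lemma \ref{Ltail} with $k_0\in\mathcal I$. Set
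\[
\mathcal G(t)=\sum_{k\in\mathcal I}p_k\int_{-X}^X\log|\tau_k(t,x)|\dd x.
\]

\emph{Step 1.} Near the real diameter of $\Delta$, $\mathcal G$ is the real part of the holomorphic function $\sum_{\mathcal I}p_k\int_{-X}^X\varphi_k\dd x$. By Lemma \ref{Ltau} (i) and \eqref{Tt}, the third derivative of this function is, for real $t$,
\[
2\frac{\mathrm d}{\mathrm dt}\sum_{k\in\mathcal I}p_k\int_{-X}^X\rho_k^2\dd x
+\sum_{k\in\mathcal I}p_k\Big[8\Re(\partial_x\bar w_k\partial_tw_k)-\partial_t\partial_x\rho_k\Big]_{x=-X}^{x=X}.
\]
The boundary terms extend holomorphically to $\Delta$. By the assumption of Theorem \ref{thm2}, the first sum is a constant minus the function of Lemma \ref{Ltail} (ii), so it also extends. Therefore there is a harmonic function $h$ on $\Delta$ such that $\mathcal G=h$ near the real diameter.

\emph{Step 2.} Let $t_*\in\Delta\setminus\mathcal D$. A \emph{signing} at $t_*$ assigns a sign $\varsigma=\pm1$ to each pair $(k,x)$ with $k\in\mathcal I$ and $\tau_k(t_*,x)=0$, in such a way that $\varsigma\Im x>0$ for all but finitely many pairs. Its \emph{cost} is the finite sum
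\[
\mathcal C=2\pi\sum_{(k,x)}p_k\,(\varsigma\Im x)_-,
\]
where zeros are counted with multiplicity.

A signing extends to nearby times as follows. The finitely many zeros with $\varsigma\Im x\leqslant0$ move holomorphically and keep their sign. The other zeros stay off the real axis, because real zeros lie in $[-X,X]$, and they receive the sign of $\Im x$. In this way the sign is locally constant on each curve.

Near the segment $(-X,X)$, the function $z\mapsto\int_{-X}^X\log|x-z|\dd x-\pi|\Im z|$ is harmonic. Moreover $|y|=2(\varsigma y)_-+\varsigma y$. Factoring the real zeros out of $\tau_k$, we deduce that for any signing,
\begin{equation}\label{cost}
\mathcal G-\mathcal C\quad\text{is harmonic near }t_*.
\end{equation}

\emph{Step 3.} At the real time $t(0)$, take $\varsigma=\operatorname{sign}\Im x$. Near this time, $\mathcal C=0$ and $\mathcal G=h$. Continue this signing along $t(\sigma)$. By \eqref{cost} and unique continuation, the identity $\mathcal C=\mathcal G-h$ holds as long as the continuation exists.

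We check that it exists up to $\sigma=1$. Suppose that it is defined for $\sigma<\sigma_*$. The function $\mathcal G$ is continuous outside $\mathcal D$, so the cost stays bounded. Hence the zeros with $\varsigma\Im x\leqslant0$ stay in a horizontal strip. By Lemma \ref{Ltail} (i), with a larger $A$, they stay in a compact set. Near $t(\sigma_*)$, the zeros in this compact set lie on finitely many holomorphic graphs, each of which carries a constant sign. So the signing extends to $\sigma_*$, and beyond it by Step 2.

At the real time $t(1)$, we have $\mathcal C=\mathcal G-h=0$. All the terms of the cost are non-negative and no zero is real, so again $\varsigma=\operatorname{sign}\Im x$ for every zero. But $\varsigma$ is constant along $(t(\sigma),x(\sigma))$, whereas $\Im x(0)$ and $\Im x(1)$ have opposite signs. This is a contradiction.
\end{proof}

\subsection{End of the proof}
Fix one solution of the family and drop the index $k$. We claim that
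\begin{equation}\label{nozero}
\tau(t,x)\neq0\qquad\text{for all }t\in\C,\ x\in\R.
\end{equation}

Let us first see why this is enough. By Lemma \ref{Ltau} (iii) and Hadamard's theorem, $\varphi$ is then affine in $t$. So is $\rho=\varphi_{xx}\geqslant0$, which is therefore independent of $t$. Then $j=0$ and $T=0$ by \eqref{laws}. On an interval where $w(0)\neq0$, the phase of $w(0)$ is constant, and $T=0$ reads $(\log|w|)_{xx}=-|w|^2$. Hence $|w|=\eta\sech(\eta(x-\sigma))$ there, the interval is $\R$, and $w$ is a soliton.

Suppose now that \eqref{nozero} fails at $(t_0,x_0)$. Since $\tau$ is positive on $\R^2$, we may assume by conjugation that $\Im t_0>0$. Consider the irreducible components of $\{\tau=0\}$ which are not of the form $\{x=\text{const}\}$. Let $Z^+$ be the union of those having no point with $t\in\R$, $\Im x\leqslant0$. Let $Z^-$ be the union of those having no point with $t\in\R$, $\Im x\geqslant0$. By Lemma \ref{Lsep}, each of these components lies in $Z^+$ or in $Z^-$.

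\smallskip
\emph{Many zeros near $x_0$.} Choose $r<\Im t_0$ and $\eta>0$ such that $\tau\neq0$ for $|t-t_0|=r$ and $|x-x_0|\leqslant2\eta$. Let $s$ be a return time as in Lemma \ref{Lrec} (i), with $\delta$ small enough. By the second case of \eqref{lim} and Rouché's theorem, the zero set of $\tau$ in
\[
\{|t-t_0-s|<r,\ |x-x_0|<2\eta\}
\]
is a non-empty finite branched covering of the $x$-disc. Each irreducible piece of it projects onto this disc and lies in $Z^+$ or in $Z^-$.

Return times have positive lower density. So there is $d>0$ such that, for arbitrarily large $S$, one of the two curves contains $N=\lceil dS\rceil$ disjoint such pieces with $s\in[0,S]$. Assume that it is $Z^+$; in the other case, exchange the two $x$-half-planes below. With $x_1=x_0-i\eta$, we get
\begin{equation}\label{many}
N\text{ points }(t,x_1)\in Z^+\text{ with }|t|\leqslant2S\text{ and }0<\Im t\leqslant2\Im t_0.
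\end{equation}

\emph{Few zeros for large real $x$.} Let $h$ be the Poisson integral of $\min(2,(|t|-1)_+)$ in the upper half-plane. There is $C_1$ such that $h(t)\leqslant C_1\Im t$ for $|t|\leqslant1/2$, and $h(t)\geqslant1$ for $|t|\geqslant C_1$. Fix $A\geqslant4$ and set $\gamma=\min(1,1/(8\kappa_1))$.

Let $x\in[S,AS]$. By Lemma \ref{Ltau} (i), $\log\tau(0,x)=o(S)$. By Lemma \ref{Ltau} (iv), $\log|\tau(t,x)|\leqslant o(S)$ on the rectangle $|\Re t|\leqslant2C_1AS$, $|\Im t|\leqslant2\gamma x$. After division by $S$, these rectangles form a compact family. Jensen's formula, transported to them by conformal maps, shows that uniformly for $x\in[S,AS]$,
\begin{equation}\label{few}
\tau(\cdot,x)\text{ has }o(S)\text{ zeros with }|t|\leqslant C_1AS\text{ and }|\Im t|\leqslant\gamma x.
\end{equation}

\emph{Comparison.} For $\Im t\geqslant0$, set
\[
\Theta(t)=\Big(AS-\Im t-AS\,h\big(t/(AS)\big)\Big)_+.
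\]
This function is continuous, subharmonic for $\Im t>0$, and supported in $|t|\leqslant C_1AS$. For $\Im x\leqslant0$, consider the points $(t,x)\in Z^+$ with $\Im t>0$, counted with the local degree of the projection on $x$. Let $\Xi(x)$ be the largest sum of at most $N$ of the corresponding values $\Theta(t)$.

By the definition of $Z^+$, none of these points can reach the real $t$-axis while $\Im x\leqslant0$. Hence $\Xi$ is continuous on the closed lower half-plane. Outside a discrete set of branch points, it is locally a maximum of finitely many subharmonic functions. So $\Xi$ is subharmonic for $\Im x<0$. Moreover $0\leqslant\Xi\leqslant NAS$.

By \eqref{many}, $\Xi(x_1)\geqslant N(AS-C_2)$, where $C_2=2(1+C_1)\Im t_0$ does not depend on $A$ or $S$. By \eqref{few}, for $S$ large and $x\in[S,AS]$, at most $N/2$ of the values $\Theta(t)$ exceed $AS-\gamma x$. Thus $\Xi(x)\leqslant NAS-N\gamma x/2$ on $[S,AS]$. Bounding $\Xi(x_1)$ by the Poisson integral of its boundary values, we obtain
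\[
\frac\gamma{2\pi}\int_S^{AS}\frac{\eta\,x\dd x}{(x-x_0)^2+\eta^2}\leqslant C_2.
\]
Letting $S\to\infty$ gives $\gamma\eta\log A\leqslant2\pi C_2$, which is false for $A$ large. This proves \eqref{nozero} and Theorem \ref{thm2}.

\section{Proof of the resolution into solitary waves}\label{S4}

\subsection{The rescaled system}
Define $U$ and $N_\pm$ by
\begin{align*}
u(t,x)&=\varepsilon\sqrt{2(1-\beta^2)}\,e^{i(\beta x/2-\beta^2t/4)}\,U(\varepsilon^2t,\varepsilon(x-\beta t)),\\
(n\pm v)(t,x)&=2\varepsilon^2N_\pm(\varepsilon^2t,\varepsilon(x-\beta t)).
\end{align*}
From now on, $(t,x)$ are the rescaled variables and $\rho$, $j$, $T$ refer to $U$. Set
\[
\alpha_\pm=1\pm\beta,\qquad c_\pm=\frac{1\mp\beta}\varepsilon,\qquad r_\pm=N_\pm-\alpha_\pm\rho,\qquad r^2=\frac{r_+^2}{\alpha_+}+\frac{r_-^2}{\alpha_-}.
\]
System \eqref{Z} becomes
\begin{equation}\label{ZR}
iU_t+U_{xx}+(2\rho+r_++r_-)U=0,\qquad\partial_tN_\pm\pm c_\pm\partial_xr_\pm=0.
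\end{equation}
The two quantities in \eqref{hyp} are equal to
\[
2(1-\beta^2)\varepsilon M(U)\qquad\text{and}\qquad2(1-\beta^2)\varepsilon^3\Big(E(U)+\frac12\int r^2\Big).
\]
After increasing $R$, we thus have $U(t)\in\B$ and $\|r_\pm(t)\|_{L^2}\lesssim1$ for all $t$. The interval $I$ now has length at least $\varepsilon^{-8}$.

The local conservation laws for the mass and the momentum are
\begin{equation}\label{ZL}
\rho_t+j_x=0,\qquad\tilde\jmath_t+\widetilde T_x=0,
\end{equation}
where
\[
\tilde\jmath=j+\frac{N_+^2-N_-^2}{\alpha_+c_+},\qquad\widetilde T=T+r^2.
\]
They are checked directly for smooth solutions, using $\alpha_+c_+=\alpha_-c_-$. By density, they hold in the sense of distributions in the energy space.

Any sequence of such solutions with $\varepsilon_m\to0$ is an approximate solution in the sense of Section \ref{S2}. Indeed, translates of $U_m$ are bounded in $L^\infty_tH^1$, with time derivatives bounded in $L^\infty_tH^{-1}$. So they converge locally uniformly along subsequences. By \eqref{ZR}, any weak limit of the translates of $r_\pm$ is independent of $x$. It belongs to $L^\infty_tL^2$, so it is zero. The limit of $U_m$ therefore solves \eqref{nls}.

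\subsection{An interaction virial estimate}
We use the scales
\[
L=\varepsilon^{-7},\qquad D=\varepsilon^{-13/2},\qquad\text{so that}\qquad\frac L{c_+}\ll D\ll L\ll|I|.
\]
A \emph{cell} is given by a time interval $[t_0,t_0+D]$ and a centre $y\in\R$. For a function $f(t,x)$, we set
\[
f_y(t)=\int_\R f(t,x)\,\zeta\Big(\frac{x-y}L\Big)\dd x,\qquad\langle f\rangle=\frac1D\int_{t_0}^{t_0+D}f_y(t)\dd t.
\]
The \emph{virial} of the cell is
\[
\mathcal V=\min_{\xi\in\R}\big\langle4|U_x-i\xi U|^2-2\rho^2+r^2\big\rangle.
\]
When $\langle\rho\rangle>0$, the minimum is attained at $\xi=\langle j\rangle/(2\langle\rho\rangle)$. In all cases,
\[
\langle\rho\rangle\mathcal V=\langle\rho\rangle\langle\widetilde T+\rho_{xx}\rangle-\langle j\rangle^2.
\]
Cut $I$ into consecutive intervals of length $D$, discarding a remainder of length less than $D$. For a function $F$ of the cell, let $\mathbf A(F)$ be the mean, over these intervals, of $L^{-1}\int_\R F\dd y$. Note that $\mathbf A(\langle\rho\rangle)\lesssim1$.

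\begin{lemma}\label{Lmor}
It holds $|\mathbf A(\langle\rho\rangle\mathcal V)|\lesssim\varepsilon^{1/2}$.
\end{lemma}

\begin{proof}
Let $h$ be the odd function such that
\[
h'(x-x')=\frac1L\int\zeta\Big(\frac{x-y}L\Big)\zeta\Big(\frac{x'-y}L\Big)\dd y.
\]
Then $|h|\lesssim L$, and by \eqref{ZL},
\[
\frac{\mathrm d}{\mathrm dt}\iint h(x-x')\tilde\jmath(x)\rho(x')=\frac1L\int\big(\widetilde T_y\rho_y-\tilde\jmath_yj_y\big)\dd y.
\]
The time average of the left-hand side is $O(L/|I|)=O(\varepsilon)$.

On the right-hand side, the functions $\rho$, $j$, $\tilde\jmath$ and $\widetilde T+\rho_{xx}$ are bounded in $L^1_x$. In the space $L^1(\mathrm dy/L)$, we have $\tilde\jmath_y-j_y=O(\varepsilon)$ and $(\rho_{xx})_y=O(L^{-2})$. In the same space, \eqref{ZL} shows that $\partial_t\rho_y$ and $\partial_t\tilde\jmath_y$ are $O(1/L)$. On each interval of length $D$, we may thus replace $\rho_y$ by $\langle\rho\rangle$, and $j_y$, $\tilde\jmath_y$ by $\langle j\rangle$. The error is $O(D/L)=O(\varepsilon^{1/2})$.
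\end{proof}

\subsection{Cells with small virial}
Let $\mathcal S\subset\B$ consist of $0$ and of the profiles \eqref{sol} which belong to $\B$. This set is closed. For a function $F$ on $\B$, we also write $F$ for the function $(t,x)\mapsto F(U(t,\cdot+x))$.

\begin{proposition}\label{Pcell}
Consider a sequence of solutions with $\varepsilon_m\to0$, and a sequence of cells such that $\langle\rho\rangle$ is bounded below by a positive constant. Then $\liminf\mathcal V\geqslant0$. If moreover $\mathcal V\to0$, then $\langle r^2\rangle\to0$ and $\langle F\rangle\to0$ for every $F\in C_c(\B\setminus\mathcal S)$.
\end{proposition}

\begin{proof}
It suffices to argue along subsequences. We take $t_0=y=0$. The minimising values of $\xi$ are bounded, so we may assume that they converge to some $\xi$. By Lemma \ref{Lstat}, we may also assume that $\langle F\rangle\to\mu(F)$ for all $F\in C_c(\B^*)$, where $\mu$ is stationary.

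\smallskip
\emph{Step 1: no loss of energy.} Let $\theta_\delta\geqslant0$ be a standard mollifier. Let $\chi_\delta$ be continuous with values in $[0,1]$, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. Define two elements of $C_c(\B^*)$ by
\[
\mathsf K_\delta(w)=\chi_\delta(|w(0)|)\,\big|\theta_\delta*(w_x-i\xi w)(0)\big|^2,\qquad
\mathsf P_\delta(w)=\chi_\delta(|w(0)|)\,|w(0)|^4.
\]
The integral $\int\mathsf K_\delta(w(\cdot+x))\dd x$ is at most $K_\xi(w)$, and it tends to $K_\xi(w)$ as $\delta\to0$. The same holds for $\mathsf P_\delta$ and $P$. In particular $\int K_\xi\dd\pi<\infty$, by Fatou's lemma. Moreover,
\[
0\leqslant\rho^2-\mathsf P_\delta\leqslant4\delta^2\rho,\qquad e_\delta:=\theta_\delta*|U_x-i\xi U|^2-\mathsf K_\delta\geqslant0.
\]
Hence, as $m\to\infty$,
\[
\mathcal V=\mu(4\mathsf K_\delta-2\mathsf P_\delta)+4\langle e_\delta\rangle+\langle r^2\rangle+O(\delta^2)+o(1).
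\]
As $\delta\to0$, the first term tends to $\int(4K_\xi-2P)\dd\pi$, which is non-negative by \eqref{vir}. This proves that $\liminf\mathcal V\geqslant0$.

We assume from now on that $\mathcal V\to0$. Then
\begin{equation}\label{noloss}
\langle r^2\rangle\to0,\qquad\lim_{\delta\to0}\limsup_{m\to\infty}\langle e_\delta\rangle=0.
\end{equation}

\emph{Step 2: the radiation identity.} Let $s$ be uniformly distributed in $[0,D]$, and write $\mathbb E$ for the mean over $s$. For $g\in C_c^\infty(\R)$, set
\[
[f]=\iint f(t,x)\,g'\Big(t-\frac x{c_+}-s\Big)\zeta\Big(\frac xL\Big)\dd x\dd t.
\]
Since $L/c_+\ll D$, we have
\begin{equation}\label{mean}
\mathbb E\big|[f]\big|\lesssim\langle|f|\rangle+o(1)\qquad\text{if $f$ is bounded in }L^\infty_tL^1_x.
\end{equation}
If $f_t+h_x=0$, then testing against $g(t-x/c_+-s)\zeta(x/L)$ gives
\[
\Big[f-\frac h{c_+}\Big]=-\frac1L\iint h\,g\Big(t-\frac x{c_+}-s\Big)\zeta'\Big(\frac xL\Big)\dd x\dd t.
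\]
The mean of the modulus of the right-hand side is $\lesssim L^{-1}\sup_t\int_{|x|\leqslant2L}|h|$.

We apply this to the equation of $N_+$, using $\int_{|x|\leqslant2L}|r_+|\lesssim L^{1/2}$. We then apply it to the two laws \eqref{ZL}, integrating the term $\rho_{xx}$ by parts. We obtain
\[
\mathbb E\big|[\rho]\big|\lesssim c_+L^{-1/2},\qquad
\mathbb E\Big|[\rho]-\frac{[j]}{c_+}\Big|+\mathbb E\Big|[\tilde\jmath]-\frac{[\widetilde T]}{c_+}\Big|\lesssim\frac1L.
\]
It follows successively that
\[
\mathbb E\big|[\rho]\big|\lesssim\varepsilon^{5/2},\qquad
\mathbb E\big|[j]\big|\lesssim\varepsilon^{3/2},\qquad
\mathbb E\Big|\Big[\widetilde T-\frac{N_+^2-N_-^2}{\alpha_+}\Big]\Big|\lesssim\varepsilon^{1/2}.
\]
Now, since $N_\pm=\alpha_\pm\rho+r_\pm$,
\[
\widetilde T-\frac{N_+^2-N_-^2}{\alpha_+}=4|U_x|^2-\vartheta\rho^2-\rho_{xx}+O(r^2+|r|\rho),
\]
where
\[
\vartheta=4-2\,\frac{1-\beta}{1+\beta}\neq4.
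\]
The weight in $[\,\cdot\,]$ has $x$-derivatives of size $O(\varepsilon)$. So $[\rho_{xx}]$ is negligible, and so is the effect of the convolution by $\theta_\delta$. Using $|U_x-i\xi U|^2=|U_x|^2-\xi j+\xi^2\rho$, \eqref{noloss} and \eqref{mean}, we conclude that
\begin{equation}\label{rad}
\lim_{\delta\to0}\limsup_{m\to\infty}\mathbb E\big|[4\mathsf K_\delta-\vartheta\mathsf P_\delta]\big|=0.
\end{equation}

\emph{Step 3: the profiles on a sound line.} Define a random measure on $\B^*$ by
\[
\nu_m^s(F)=\int F\Big(U_m\Big(s+\frac x{c_+},\cdot+x\Big)\Big)\zeta\Big(\frac xL\Big)\dd x.
\]
By \eqref{count} and $L/c_+\ll D$, we have $\mathbb E\nu_m^s\to\mu$.

To control $\nu_m^s$, take $g_0\in C_c^\infty(\R)$ with $g_0\geqslant0$ and $g_0=1$ on $[-1,1]$, and set
\[
\Lambda_m(s)=\iint\rho\,g_0\Big(t-\frac x{c_+}-s\Big)\zeta\Big(\frac x{4L}\Big)\dd x\dd t.
\]
We test the first law in \eqref{ZL} against the same weight, with $g_0$ replaced by a bounded primitive. We do so over a time interval of length $O(L/c_+)$ which contains the support of the above integrand. This gives
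\[
\Lambda_m(s)\leqslant C_0+\frac1{c_+}\iint|j|\,g_0\Big(t-\frac x{c_+}-s\Big)\zeta\Big(\frac x{4L}\Big)\dd x\dd t,
\]
and the last term has mean $O(\varepsilon)$. Thus the $\Lambda_m$ are uniformly integrable, and $\Lambda_m\leqslant C_0+1$ with probability tending to $1$.

Let $\mathcal K\subset\B^*$ be compact. Recall that $U_m$ is an approximate solution. If $U_m(s+x/c_+,\cdot+x)\in\mathcal K$ and $m$ is large, then $\iint\rho$ is bounded below on a rectangle of fixed size and duration $1$ centred at $(s+x/c_+,x)$. Integrating in $x$, we get $\nu_m^s(\mathcal K)\lesssim\Lambda_m(s)$. Therefore, along a subsequence, $\nu_m^s$ converges in law to a random Radon measure $\nu$, and
\begin{equation}\label{Enu}
\mathbb E\nu=\mu.
\end{equation}

Almost surely, $\nu$ is the vague limit of a subsequence of measures $\nu_m^{s_m}$ with $\Lambda_m(s_m)\leqslant C_0+1$. For such a sequence, we extract profiles in the usual way. We choose successively points $x_m^1,x_m^2,\ldots\in[-2L,2L]$, with diverging mutual distances. Each of them almost maximises the limit of $|U_m(s_m+x/c_+,x)|$ among the sequences which move away from the previous ones. We stop if this limit is zero. Let
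\[
w_k=\lim_mU_m\Big(s_m+\frac{x_m^k}{c_+},\cdot+x_m^k\Big),\qquad p_k=\lim_m\zeta\Big(\frac{x_m^k}L\Big).
\]
By Fatou's lemma and the conservation of mass for \eqref{nls}, $\sum_kM(w_k)\leqslant C_0+1$. If there are infinitely many $w_k$, they therefore tend to $0$ in $L^\infty$. Since $c_+\to\infty$, bounded pieces of the line become horizontal in the limit. Hence
\begin{equation}\label{atoms}
\nu(F)=\sum_kp_k\int_\R F(w_k(\cdot+x))\dd x.
\end{equation}
We discard the indices with $p_k=0$, and we also denote by $w_k$ the solution of \eqref{nls} with data $w_k$. By \eqref{Enu} and Lemma \ref{Lstat}, almost surely all the $w_k$ are recurrent and $\sum_kp_kK_\xi(w_k)<\infty$.

\smallskip
\emph{Step 4: rigidity.} Since $U_m$ is an approximate solution, for $F\in C_c(\B^*)$,
\[
\mathbb E\Big|[F]-\int g'(t)\,\nu_m^s(F\circ\Phi_t)\dd t\Big|\to0.
\]
Take $F=4\mathsf K_\delta-\vartheta\mathsf P_\delta$. Let $m\to\infty$ and then $\delta\to0$, using \eqref{rad}, \eqref{atoms} and Fatou's lemma. We find that, almost surely,
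\[
\int g'(t)\sum_kp_k\,(4K_\xi-\vartheta P)(w_k(t))\dd t=0.
\]
This holds simultaneously for a countable dense set of functions $g$, so the sum is constant in time. The quantity $K_\xi-P$ is conserved by \eqref{nls}, and $\vartheta\neq4$. Hence $\sum_kp_kP(w_k(t))$ is constant.

By Theorem \ref{thm2}, all the $w_k$ are solitons. Thus $\nu$ is almost surely carried by $\mathcal S$. By \eqref{Enu}, so is $\mu$, which completes the proof.
\end{proof}

\subsection{End of the proof}
For every cell, $\mathcal V\geqslant-2\langle\rho^2\rangle\geqslant-C\langle\rho\rangle$. Together with the first part of Proposition \ref{Pcell}, this shows that $\mathcal V\geqslant-o(1)$ as $\varepsilon\to0$, uniformly over all solutions and all cells. Lemma \ref{Lmor} then gives
\begin{equation}\label{absV}
\mathbf A(\langle\rho\rangle|\mathcal V|)\to0\qquad\text{as }\varepsilon\to0,
\end{equation}
uniformly in the solution and in $I$.

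For $F\in C_c(\B\setminus\mathcal S)$ with $F\geqslant0$, and for $A\geqslant1$, set
\[
f(t,x)=F(U(t,\cdot+x))+\mathbf 1_{\{|U(t,x)|\geqslant1/A\}}\int_{x-A}^{x+A}r^2(t,x')\dd x'.
\]
Then $\int f\dd x\lesssim1$. For a cell, define
\[
\bar f=\frac1D\int_{t_0}^{t_0+D}\int_{|x-y|\leqslant L/2}f\dd x\dd t.
\]
If $\bar f>0$, then $\rho_y\geqslant2M_0$ at some time of the cell, where $M_0>0$ depends only on $F$, $A$ and $R$. Since $|\partial_t\rho_y|\lesssim1/L$, it follows that $\langle\rho\rangle\geqslant M_0$ for $\varepsilon$ small.

Let $\eta>0$. By Proposition \ref{Pcell}, there is $\eta'>0$ such that, for $\varepsilon$ small, $\langle\rho\rangle\geqslant M_0$ and $|\mathcal V|\leqslant\eta'$ imply $\bar f\leqslant\eta$. For all cells, we thus have
\[
\bar f\lesssim\frac{\langle\rho\rangle}{M_0}\Big(\eta+\frac{|\mathcal V|}{\eta'}\Big).
\]
Applying $\mathbf A$, using \eqref{absV} and letting $\eta\to0$, we obtain
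\begin{equation}\label{final}
\frac1{|I|}\int_I\int_\R f\dd x\dd t\to0\qquad\text{as }\varepsilon\to0.
\end{equation}

Suppose that Theorem \ref{thm1} fails along a sequence $\varepsilon_m\to0$, with the constant $C$ determined below. The times at which its conclusion fails fill a proportion at least $\delta$ of $I$. Take a countable family of functions $F$ whose positivity sets cover $\B\setminus\mathcal S$, and take all the integers $A$. By \eqref{final} and a diagonal argument, we find such times $t_m$ with $\int f(t_m,x)\dd x\to0$ for each pair $(F,A)$.

By Fatou's lemma, every limit of translates $U_m(t_m,\cdot+x_m)$ then belongs to $\mathcal S$. If this limit is non-zero, we also have $r_\pm(t_m,\cdot+x_m)\to0$ in $L^2_{\rm loc}$.

Extract successively the limits of height at least $\delta/4$. Each of them has mass at least $\delta/2$, so their number is $N\leqslant2R/\delta$. We obtain profiles $S_k$ of the form \eqref{sol}, with $\sigma=0$ and with parameters $\eta_k\geqslant\delta/4$ and $\xi_k$ bounded in terms of $R$ and $\delta$. We also obtain centres $x_m^k$, with diverging mutual distances, such that
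\[
\limsup_{m\to\infty}\Big\|U_m(t_m)-\sum_{k=1}^NS_k(\cdot-x_m^k)\Big\|_{L^\infty}\leqslant\frac\delta4
\]
and
\[
N_\pm(t_m,\cdot+x_m^k)\to\alpha_\pm|S_k|^2\quad\text{in }L^2_{\rm loc}.
\]

In the original variables, $(S_k,\alpha_\pm|S_k|^2)$ corresponds, up to a relative error $O(\varepsilon)$, to a profile \eqref{sw} with $\sqrt{\omega_k}=\varepsilon\eta_k$ and $\beta_k=\beta+2\varepsilon\xi_k$. So the conclusion of Theorem \ref{thm1} holds at the time $t_m$ for $m$ large, with a constant $C$ depending only on $\beta$, $R$ and $\delta$. This contradiction completes the proof.

\end{document}
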